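\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\area}{area}

\title[The random wave conjecture for Maass forms]{Small-scale equidistribution and the random wave conjecture for Maass forms}
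\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that real Laplace eigenfunctions on a surface converge locally to Berry's Gaussian wave as soon as they equidistribute in phase space and their fourth moment tends to $3$. Combined with known results on these two hypotheses, this proves the conjectures of Berry and Hejhal--Rackner, in the sense of convergence in distribution, for Hecke--Maass cusp forms on the modular surface, for dihedral forms, and for Eisenstein series. It also gives the asymptotic number of their nodal domains in any disc.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{random plane wave} is the centered Gaussian field $\Psi:\R^2\to\R$ with
\[
\E[\Psi(z)\Psi(z')]=J_0(|z-z'|).
\]
It describes a random spherical harmonic of high degree at the scale of its wavelength. To compare it with deterministic functions, let $S$ be a smooth Riemannian surface of finite area, with area measure $m$ normalized to have mass $1$. Let $\phi_n$ be real solutions of $\Delta\phi_n+t_n^2\phi_n=0$ with $t_n\to\infty$. Take a small disc $U\subset S$ with a smooth orthonormal frame, draw $x\in U$ according to area, and put
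\[
\Phi_n(z)=\phi_n\big(\exp_x(z/t_n)\big).
\]
Only the base point is random. The sequence \emph{obeys the random wave law} if, for every $U$, the field $\Phi_n$ converges in distribution to $\Psi$ in the topology of local $C^\infty$ convergence.

\begin{theorem}\label{thm:main}
Each of the following sequences obeys the random wave law as the eigenvalue tends to infinity:
\begin{enumerate}
\item[(a)] the real Hecke--Maass cusp forms for $\mathrm{SL}_2(\mathbb Z)$, with $\int\phi_n^2\,dm=1$;
\item[(b)] the dihedral Maass newforms of a fixed squarefree level $D\equiv1\pmod 4$ and nebentypus $\chi_D$, normalized in the same way;
\item[(c)] the Eisenstein series $E(\cdot,\frac12+it)/\sqrt{(6/\pi)\log t}$ for $\mathrm{SL}_2(\mathbb Z)$, multiplied by a unimodular constant that makes them real.
\end{enumerate}
In particular, their values on any disc $U$ become normally distributed with variance $1$. The number of nodal domains contained in $U$ is asymptotic to $\nu\, t_n^2\area(U)$, where $\nu>0$ is the Nazarov--Sodin constant of $\Psi$.
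\end{theorem}

No exceptional subsequence is removed. Arithmetic enters only through two inputs that we quote, quantum unique ergodicity and the fourth moment. For (a), the unconditional fourth moment is the main result of the recent preprint \cite{FM}. Without that preprint, (a) holds under the generalized Lindel\"of hypothesis by \cite{BK}, and (b) and (c) are unaffected. What we prove is that, on any surface, these two inputs are enough.

\begin{theorem}\label{thm:fourth}
Suppose that the microlocal lifts of $\phi_n$ converge on compact sets to the Liouville probability measure, and that
\[
\limsup_{n\to\infty}\int_{S_0}\phi_n^4\,dm\le 3
\]
for every compact $S_0\subset S$. Then $\phi_n$ obeys the random wave law.
\end{theorem}

The hypotheses force almost every ergodic component of a limit of $\Phi_n$ to have covariance $J_0$. The following rigidity statement then identifies the limit.

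\begin{theorem}\label{thm:erg}
Let $\Phi$ be a real, stationary, ergodic random field on $\R^2$ with finite variance. If its spectral measure is absolutely continuous with respect to arc length on the unit circle, then $\Phi$ is Gaussian.
\end{theorem}

This also shows how much is contained in small-scale equidistribution. Suppose $\phi_n$ is bounded in $L^2_{\rm loc}$, and consider
\[
X_h=\frac1{\pi R^2}\int_{|z|<R}\Phi_n(z)\Phi_n(z+h)\,dz .
\]
For $h=0$ this is the normalized mass of a ball of radius $R/t_n$, and the other values of $h$ resolve that mass by direction. The random wave law holds \emph{if and only if} each $X_h$ tends to $J_0(|h|)$ in probability as $n\to\infty$ and then $R\to\infty$. Indeed, by the ergodic theorem this condition says that almost every ergodic component of every limit has covariance $J_0$. One implication is thus Theorem~\ref{thm:erg}, and the other is the ergodicity of $\Psi$.

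A rough count suggests why Theorem~\ref{thm:erg} should hold. A solution of the Helmholtz equation on a disc of radius $\rho$ has about $\rho$ degrees of freedom, while the disc has about $\rho^2$ cells of unit size. Changing the statistics of so many cells with so few parameters is an overdetermined problem, and its solutions should be rigid. Rigid solutions do exist when the circle is replaced by a parabola: they are the theta series, whose limit laws are not Gaussian \cite{Ma}. They come with an action of $\mathrm{SL}_2(\R)$, for which the circle has no room.

The proof follows this picture. In Section~\ref{sec:moment} we show that the fourth moment of an ergodic wave with continuous spectrum is automatically Gaussian, and in Section~\ref{sec:deduce} we deduce Theorems~\ref{thm:main} and~\ref{thm:fourth} from Theorem~\ref{thm:erg}. We then assume that Theorem~\ref{thm:erg} fails. In Section~\ref{sec:extremal} we choose a wave that is as far from Gaussian as possible, and find that any nearby copy of it is its image under a Lie group of symmetries. Sections~\ref{sec:algebra} and~\ref{sec:transport} show that two nearby samples of this wave can only drift apart along the group, and that the drift is affine. In Section~\ref{sec:count} we remove the drift one scale at a time. With probability $\rho^{-o(1)}$, the wave then resembles a rotation of one fixed function on a disc of radius $\rho$. The fourth moment bounds this probability by $O(1/\rho)$, which is a contradiction.

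Our starting point is the work of de Courcy-Ireland \cite{dCI}, who showed that random spherical harmonics equidistribute almost down to the wavelength. The interest of such results rests on Berry's conjecture \cite{Be} that random waves model chaotic eigenfunctions. Hejhal and Rackner \cite{HR} made the conjecture precise for the values of Maass forms, and the stronger local formulation used here is due to Ingremeau \cite{In} and Ab\'ert--Bergeron--Le Masson \cite{ABL}. It is known for certain eigenfunctions of the flat torus \cite{Bo,BW,In}, and Backhausz and Szegedy \cite{BS} proved a weak form for random regular graphs. For Maass forms, previous work concerns low moments \cite{Li,So,BK,HK,DK,Ki,FM}. Lower bounds for the number of nodal domains were initiated by Ghosh, Reznikov and Sarnak \cite{GRS}; see also \cite{Ki,Ze}. Their method counts domains meeting a curve of symmetry, of which there are $O(t_n)$, whereas Bogomolny and Schmit \cite{BoS} predict the order $t_n^2$. Theorem~\ref{thm:erg} is a statement of the type discovered by Foia\c s and Str\u atil\u a \cite{FS} for Kronecker sets and extended to independent Helson sets by Parreau \cite{Pa}. The circle is neither. Our comparison of nearby orbits is modeled on Ratner's \cite{Ra}, and Proposition~\ref{prop:rigid} is a local form of simplicity in the sense of del Junco and Rudolph \cite{dJR}.

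\section{Some facts from ergodic theory and analysis}

A \emph{system} is a measure-preserving action $T$ of $\R^2$ on a standard probability space $(X,\prob)$. We write $\|\cdot\|$ for the $L^2$ norm and $\sigma_H$ for the spectral measure of $H\in L^2(X)$. A \emph{wave} is a function $H$ for which $\sigma_H$ is carried by the unit circle. The associated random field is $z\mapsto H(T^zx)$. The letter $C$ denotes constants that may change from line to line.

\begin{fact}\label{fact:spec}
\textbf{(Spectra)} Functions with disjoint spectra are orthogonal. If two functions have compact spectra $A$ and $A'$, their product has spectrum in $A+A'$. In an ergodic system, $\sigma_H(\{0\})=|\E H|^2$.
\end{fact}

A \emph{self-joining} is a probability measure on $X\times X$ that is invariant under the diagonal action and has both marginals equal to $\prob$. The \emph{graph} of an automorphism $g$ is the law of $(x,gx)$.

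\begin{fact}\label{fact:join}
\textbf{(Joinings \cite{Gl})} Two ergodic extensions of a system have an ergodic joining over it, and inverse limits of ergodic systems are ergodic. If $X$ is ergodic, then almost every ergodic component of a self-joining is a self-joining, and an ergodic self-joining of a factor lifts to an ergodic self-joining of $X$.
\end{fact}

\begin{fact}\label{fact:GY}
\textbf{(Gleason--Yamabe \cite{Ta})} A locally compact group has an open subgroup $G'$ such that every neighborhood of the identity contains a compact normal subgroup $N$ of $G'$ with $G'/N$ a Lie group.
\end{fact}

\begin{fact}\label{fact:avg}
\textbf{(Models and averages \cite{Va,Te})} A measure-preserving action of a second countable Lie group can be realized as a continuous action on a compact metric space. For an ergodic action of $\R^d$, a function $f\in L^1$ and any ball $B\subset\R^d$, the average of $f(T^yx)$ over $y\in\rho B$ tends to $\E f$ almost surely as $\rho\to\infty$.
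\end{fact}

\begin{fact}\label{fact:divcurl}
\textbf{(Div-curl lemma)} Suppose planar vector fields $j_n,j_n'$ and their divergences are bounded in $L^2_{\rm loc}$, and that $(j_n,j_n')$ generates a Young measure. Then at almost every point, the expectation under this measure satisfies $\E[j\wedge j']=\E j\wedge\E j'$.
\end{fact}

Indeed, up to strongly convergent terms the fields are rotated gradients, and one applies Jensen's inequality for gradient Young measures \cite{KP} to $\pm\det$.

\section{An exact formula for the fourth moment}\label{sec:moment}

Let $\mathcal A$ be the set of pairs $(\xi,\xi')$ of unit vectors with $\xi'=\pm\xi$. The next lemma rests on the geometry behind Zygmund's $L^4$ inequality \cite{Zy}.

\begin{lemma}\label{lem:four}
Every wave in an ergodic system satisfies $\|H\|_4\le C\|H\|$, with an absolute constant. If $H$ is real with spectral measure $\sigma$, then
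\begin{equation}\label{eq:four}
\E H^4\ge 3(\sigma\otimes\sigma)(\mathcal A^c)+(\sigma\otimes\sigma)(\mathcal A),
\end{equation}
with equality if $\sigma$ has no atoms.
\end{lemma}

\begin{proof}
For the first claim we may assume that $\sigma=\sigma_H$ lives on a short arc. Write $H_J$ for the spectral projection of $H$ to $J$. Let $J,J'$ be subarcs of length $\theta$ at distance comparable to $\theta$, and take the first coordinate axis parallel to a tangent of $J$. Fix a nonzero Schwartz function $\chi$ with compact Fourier support. Multiply $H_J(T^zx)$ and $H_{J'}(T^zx)$ by $\chi(\theta z_1/R,\theta^2z_2/R)$, and call the results $u$ and $v$. Their Fourier supports lie within vertical distance $O(\theta^2/R)$ of two arcs whose slopes differ by about $\theta$. A translate of one support therefore meets the other in area $O(\theta^3/R^2)$. By Cauchy--Schwarz and Plancherel,
\[
\frac{\theta^3}{R^2}\int|u\bar v|^2\le C\Big(\frac{\theta^3}{R^2}\int|u|^2\Big)\Big(\frac{\theta^3}{R^2}\int|v|^2\Big).
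\]
Let $R\to\infty$ and apply the ergodic theorem, truncating on the left. This gives $\|H_J\overline{H_{J'}}\|^2\le C\sigma(J)\sigma(J')$.

A Whitney decomposition writes $|H|^2$ as a sum of such products over dyadic lengths $\theta\ge\theta_0$, plus a remainder with spectrum within $O(\theta_0)$ of the origin. The sets $J-J'$ have bounded overlap, so the sum has norm at most $C\|H\|^2$. Let $A_R$ denote averaging at scale $R$ against a Schwartz kernel whose Fourier transform equals $1$ near $0$. For small $\theta_0$ the operator $1-A_R$ annihilates the remainder, so $\|(1-A_R)|H|^2\|\le C\|H\|^2$. Since $A_R|H|^2\to\|H\|^2$ in $L^1$, Fatou's lemma gives the first claim.

Now let $H$ be real. Partition the circle into sets $S_i=J_i\cup(-J_i)$, where the $J_i$ are short arcs whose endpoints are not atoms, and put $H_i=H_{S_i}$. We claim that
\begin{equation}\label{eq:pieces}
\E H^4=3\sum_{i\ne j}\sigma(S_i)\sigma(S_j)+\sum_i\E H_i^4 .
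\end{equation}
By the $L^4$ bound we may assume that the $H_i$ have disjoint compact spectra. A nonzero vector is a sum of two unit vectors in at most one way, up to order. By Fact~\ref{fact:spec}, the functions $H_i^2-\sigma(S_i)$ and $H_iH_j$ $(i<j)$ are thus orthogonal to one another and to the constants. In particular $\E H_i^2H_j^2=\sigma(S_i)\sigma(S_j)$ for $i\ne j$, and expanding $\|H^2\|^2$ gives \eqref{eq:pieces}. Finally, $\sigma(S_i)^2\le\E H_i^4\le C\sigma(S_i)^2$, and $\sum\sigma(S_i)^2\to(\sigma\otimes\sigma)(\mathcal A)$ as the partition is refined.
\end{proof}

The real waves with atomless spectral measure form a Hilbert space, on which $\E H^4=3\|H\|^4$. By polarization,
\begin{equation}\label{eq:wick}
\operatorname{Cov}(H_1H_2,H_3H_4)=\langle H_1,H_3\rangle\langle H_2,H_4\rangle+\langle H_1,H_4\rangle\langle H_2,H_3\rangle .
\end{equation}
It will be important that this holds in every ergodic system, and so in every ergodic joining.

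\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:fourth}}\label{sec:deduce}

In this section we assume Theorem~\ref{thm:erg}.

\begin{proof}[Proof of Theorem~\ref{thm:fourth}]
Cover $S$ by countably many isothermal charts. In one of them write the metric as $a(x)^2|dx|^2$, and use the frame parallel to the axes. By interior elliptic estimates, every $(\nabla/t_n)^k\phi_n$ is bounded in $L^4_{\rm loc}$. Hence any subsequence has a further subsequence along which $(x,\Phi_n)$ converges in distribution in every chart. Let $\E_x$ be the expectation for the limiting field $\Phi$, conditional on $x$. For almost every $x$, this field is stationary and solves $\Delta\Phi+\Phi=0$. The $L^4$ bounds let second moments pass to the limit, so equidistribution in phase space says that its spectral measure is normalized arc length $\omega$. By Fatou's lemma,
\begin{equation}\label{eq:atmost}
\int_S\E_x\Phi(0)^4\,dm(x)\le3 .
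\end{equation}
Let $\sigma$ be the spectral measure of the ergodic component of $\Phi$. It is a random symmetric measure with $\E_x\sigma=\omega$.

For a real homogeneous polynomial $p$ of odd degree, put
\[
\psi_n=p(\nabla/t_n)\phi_n,\qquad j_n=t_n^{-1}(\phi_n\nabla\psi_n-\psi_n\nabla\phi_n).
\]
Commuting $p(\nabla/t_n)$ with $a^2$ shows that $(\partial_1^2+\partial_2^2+t_n^2a^2)\psi_n=O(t_n)$ in $L^4_{\rm loc}$. So $j_n$ and its divergence are bounded in $L^2_{\rm loc}$. Up to a power of $a(x)$, the Young measure of $j_n$ at $x$ is the law of $j(0)$, where
\[
j=\Phi\,\nabla p(\nabla)\Phi-(p(\nabla)\Phi)\,\nabla\Phi .
\]
On an ergodic component, $j$ has mean $\pm2\int\xi\,p(\xi)\,d\sigma$. Define $j'$ in the same way from a second polynomial $p'$. Both fields are stationary and divergence free, so their spectral components at a frequency $\kappa\ne0$ are parallel to $\kappa^\perp$. On each ergodic component, the mean of $j\wedge j'$ is therefore the wedge product of the means. Fact~\ref{fact:divcurl} now gives
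\[
\E_x\iint(\xi\wedge\xi')p(\xi)p'(\xi')\,d\sigma\,d\sigma=\iint(\xi\wedge\xi')p(\xi)p'(\xi')\,d\omega\,d\omega .
\]
If $p$ or $p'$ has even degree, both sides vanish by symmetry. Hence $\E_x[\sigma\otimes\sigma]=\omega\otimes\omega$ on $\mathcal A^c$, and \eqref{eq:four} gives
\[
\E_x\Phi(0)^4\ge3+\E_x(\sigma\otimes\sigma)(\mathcal A).
\]
By \eqref{eq:atmost} the last term vanishes for almost every $x$. Thus $\E_x[\sigma\otimes\sigma]=\E_x\sigma\otimes\E_x\sigma$, which means that $\sigma=\omega$ almost surely. By Theorem~\ref{thm:erg}, almost every ergodic component has the law of $\Psi$. This law is isotropic, so the choice of frame does not matter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We delete the elliptic points, and in (b) we pass to the double cover on which the forms are functions. In (a) and (b), the microlocal lifts converge to Liouville measure by Lindenstrauss \cite{Li} and Soundararajan \cite{So}. The limit $\int\phi_n^4\,dm\to3$ is proved in \cite{FM} for (a) and in \cite[Theorem~1.9]{HK} for (b). In (c), equidistribution is due to Luo and Sarnak \cite{LS}, and in phase space to Jakobson \cite{Ja}. Djankovi\'c and Khan \cite{DK} prove that the normalized truncated series has fourth moment tending to $3$. Truncation changes $\phi_n$ by $o(1)$ on compact sets. So Theorem~\ref{thm:fourth} applies in all three cases.

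The nodal count follows as in \cite{NS,In}. Let $N_R$ be the number of nodal domains contained in the disc $|z|<R$. It is continuous at almost every sample of $\Psi$, and $N_R(\Phi_n)=O(R^2)$ by the Faber--Krahn inequality. Hence $\E N_R(\Phi_n)\to\E N_R(\Psi)$, which is $(\nu+o(1))\pi R^2$ as $R\to\infty$ by \cite{NS}. Up to a boundary error $O(Rt_n)$, the quantity $t_n^2\area(U)\E N_R(\Phi_n)/(\pi R^2)$ counts the nodal domains in $U$ with weights at most $1+o(1)$. The weight is $1-O(R^{-1/2})$ for domains of diameter at most $\sqrt R/t_n$. The metric is analytic, and by equidistribution the harmonic function $\phi_n(x)e^{t_ns}$ has doubling index $O(t_n)$. So the nodal length in $U$ is $O(t_n)$ \cite{DF,Lin}, and there are only $O(t_n^2/\sqrt R)$ larger domains. Let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\section{An extremal wave and its symmetries}\label{sec:extremal}

From now until the end of Section~\ref{sec:count}, we assume that Theorem~\ref{thm:erg} is false. For a tuple $F$ of waves and a self-joining $\lambda$, write
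\[
\cE(\lambda)=\int|F(x')-F(x)|^2\,d\lambda(x,x').
\]

\begin{proposition}\label{prop:rigid}
There exist an ergodic system $X$, a connected Lie group $G$ of automorphisms of $X$ containing $T$ in its center, and a closed $G$-invariant space $W\ne0$ of real waves with absolutely continuous spectral measures, with the following properties. The action of $G$ on $W$ is continuous and faithful. For some finite tuple $F$ of $G$-smooth vectors in $W$ with bounded spectral densities, every ergodic self-joining $\lambda$ with $\cE(\lambda)$ small enough is the graph of $\exp A$, where $A$ lies in the Lie algebra $\fg$ of $G$ and $|A|^2\le C\cE(\lambda)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a maximizer.} Some linear combination of values of the field in Theorem~\ref{thm:erg} is not Gaussian. It is an $L^2$ limit of real waves with bounded spectral density, so one of these is not Gaussian either. After scaling, we obtain such a wave $H$ with $e^{\|H\|^2/2}\E e^{iH}\ne1$. Fix a multiple $\mu$ of arc length with $\sigma_H\le\mu$. Choose $\vartheta\in\R$ and $c>0$ so that $\cQ(H)>\cQ(0)$, where
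\[
\cQ(H)=\cQ_0(H)-c\|H\|^2,\qquad \cQ_0(H)=e^{\|H\|^2/2}\,\E\cos(H+\vartheta).
\]
We maximize $\cQ$ over all real waves with $\sigma_H\le\mu$ in all ergodic systems. Within one system these waves form a closed convex set.

The fields of a maximizing sequence are tight in $C^\infty(\R^2)$. Pass to a limit in distribution. By Lemma~\ref{lem:four} the covariances converge too. Each covariance $r$ satisfies $\int_{|z|<R}r^2\le CR$. So by \eqref{eq:wick}, the average of $H(T^zx)H(T^{z+h}x)$ over $|z|<R$ has variance $O_h(1/R)$, uniformly along the sequence. The limit inherits this bound, and hence almost all of its ergodic components have the same covariance. One of them attains the supremum. Call this maximizer $F_0$. It is nonzero because the supremum exceeds $\cQ(0)$.

\emph{Step 2: few copies are close together.} A \emph{copy} is a wave whose field has the same law as that of $F_0$. We claim that there are $\delta>0$ and numbers $n(\epsilon)$ such that, in any ergodic system, an $\epsilon$-separated set of copies within $2\delta$ of a given copy $H$ has at most $n(\epsilon)$ elements.

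Work in the Hilbert space of real waves with absolutely continuous spectral measure. The Hessian of $\cQ_0$ at $H$ is
\[
\cQ_0''(h,h)=-e^{\|H\|^2/2}\,\E\big[\cos(H+\vartheta)(h^2-\|h\|^2)\big]+O\big(|\langle H,h\rangle|\,\|h\|\big).
\]
If the $h_i$ are orthonormal, then so are the functions $(h_i^2-1)/\sqrt2$, by \eqref{eq:wick}. Bessel's inequality gives $\sum_i\cQ_0''(h_i,h_i)^2\le C$. The spectral projection $\Pi$ of the Hessian to $[c/2,\infty)$ therefore has rank bounded independently of the system. By the $L^4$ bound, the Hessian is also a Lipschitz function of the base point on bounded sets.

Let $H',H''$ be copies within $2\delta$ of $H$, and put $h=H'-H''$. Both are maximizers and their midpoint is a competitor. Hence $\cQ_0''(h,h)\ge2c\|h\|^2$ somewhere on the segment between them. If $\delta$ is small, then at $H$ we have
\[
c\|h\|^2\le\cQ_0''(h,h)\le C\|\Pi h\|^2+\tfrac c2\|h\|^2 .
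\]
So $\Pi$ is bi-Lipschitz on these copies, and the claim follows.

\emph{Step 3: a locally compact group.} For an ergodic system $Y$ containing $F_0$, let $\cS_k(Y)$ be the set of copies joined to $F_0$ by a chain of copies with at most $k$ steps, each shorter than $\delta$. Let $\cS(Y)$ be the union of these sets. By Step 2 and induction on $k$, the size of a $1/l$-separated subset of $\cS_k(Y)$ is bounded independently of $Y$. Enumerate the pairs $(k,l)$, and for each in turn pass to an ergodic extension that maximizes this size. Let $Y$ be the inverse limit. In any ergodic extension $Y'$ of $Y$ the chosen separated sets remain maximal. Thus $\cS(Y')\subset L^2(Y)$, and so $\cS(Y')=\cS(Y)$.

The set $\cS=\cS(Y)$ is closed, and it is $T$-invariant because $\R^2$ is connected. Let $X_0$ be the factor it generates. By Fact~\ref{fact:join}, no ergodic extension of $X_0$ enlarges $\cS$ either. Let $G_0$ be the group of automorphisms of $X_0$ that commute with $T$ and preserve $\cS$, with the topology of pointwise convergence on $\cS$. If $\|F_0\circ g-F_0\|<\delta$, then $g$ and $g^{-1}$ map each $\cS_k$ isometrically into the relatively compact set $\cS_{k+1}$. By the Arzel\`a--Ascoli theorem, $G_0$ is locally compact.

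Consider an ergodic self-joining of $X_0$ in which $\|F_0(x')-F_0(x)\|<\delta$. It is an ergodic extension of each coordinate. The copies joined by chains to $F_0(x)$ are thus the functions $H(x)$ with $H\in\cS$, and those joined to $F_0(x')$ are the functions $H(x')$. These two families coincide. So the two coordinates generate the same $\sigma$-algebra, and the joining is the graph of an element of $G_0$.

\emph{Step 4: a Lie group.} Take $G'\subset G_0$ from Fact~\ref{fact:GY}. It contains $T$. Choose a tuple of elements of $\cS$, including $F_0$, and a small $\epsilon<\delta$, so that the elements of $G_0$ moving the tuple by less than $\epsilon$ lie in a compact subset of $G'$. Choose $N$ as in Fact~\ref{fact:GY}, moving the tuple by less than $\epsilon/10$. Let $W$ be the space of $N$-invariant vectors in the closed span of $\cS$, let $X$ be the factor generated by $W$, and let $G$ be the quotient of $G'$ that acts faithfully on $W$. Then $G$ is a Lie group.

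Averaging over $N$ and smoothing over $G$ preserve the condition $\sigma_H\le\mu$. So smooth vectors with bounded spectral density are dense in $W$, and we can choose a tuple $F$ of them within $\epsilon/5$ of the original tuple. Lifting to $X_0$ and using Step 3, we see that an ergodic self-joining of $X$ with $\cE(\lambda)<\epsilon^2/4$ is the graph of an element of a fixed compact subset of $G$.

In particular, the stabilizer of $F$ is a compact Lie group. Adding finitely many vectors to $F$ makes it trivial. Then $g\mapsto F\circ g$ is an injective immersion, and the bound $|A|^2\le C\cE(\lambda)$ follows by compactness. Finally, replace $G$ by its identity component.
\end{proof}

\section{Conserved quantities}\label{sec:algebra}

Here we enlarge $\R^2$ to an abelian group of symmetries along which only affine drift is possible. This is the step that fails for the parabola.

We identify $A\in\fg_\C$ with the operator $AH=\frac{d}{ds}H\circ\exp(sA)|_{s=0}$, extended complex linearly, on the smooth vectors of $W_\C$. Its adjoint is $-\bar A$. If $\partial_1,\partial_2$ generate $T$, then
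\[
\zeta=\partial_1+i\partial_2
\]
is central and unitary, has no eigenvalues, and satisfies $\zeta^{-1}=-\bar\zeta\in\fg_\C$. Put $w=\zeta^2$.

Let $\fa\subset\fg$ be an abelian ideal containing $\partial_1$ and $\partial_2$, with basis $e_1,\dots,e_d$, and let $\fc$ be its centralizer in $\fg$. By the spectral theorem, $e_b$ acts as multiplication by $i\eta_b$, where $\eta\in\fa^*$. ``Almost everywhere'' refers to the spectral type of $W_\C$. We use the following terms.
\begin{itemize}
\item A \emph{relation} is a polynomial $q(\eta)$ that vanishes almost everywhere.
\item The ideal $\fa$ is \emph{elliptic} if for each nonzero $\kappa\in\fa^*$ some relation has $\kappa\cdot\nabla q\ne0$ almost everywhere.
\item A \emph{derivation} is a linear map $D:\fa_\C\to\fc_\C$ with $\sum_b\partial_bq(\eta)\,De_b=0$ for every relation. Equivalently, $D$ extends by the Leibniz rule to the algebra of operators generated by $\fa$.
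\item A \emph{biderivation} is a bilinear map $\fa_\C\times\fa_\C\to\fc_\C$ that is a derivation in each variable.
\end{itemize}

\begin{lemma}\label{lem:seed}
There is an elliptic $\fa$ with no nonzero biderivation.
\end{lemma}

\begin{proof}
For a subspace $\fh\subset\fg_\C$, let
\[
\fh[k]=\{B: B,wB,\dots,w^kB\in\fh\}.
\]
This is zero for $k\ge\dim\fg$, since $w$ has no eigenvalues. Start from $\fh_0=\fg_\C$. As long as $\fh_r[2]\ne0$, let $k_r\ge2$ be the largest integer with $\fb_r=\fh_r[k_r]\ne0$, and put
\[
\fm_r=\sum_{j=0}^{k_r}w^j\fb_r,\qquad \fh_{r+1}=\{A\in\fh_r:A\fm_r=0\}.
\]
These are ideals stable under complex conjugation. The ideal $\fm_r$ is abelian because $[\fb_r,\fb_r]\subset\fh_r[2k_r]=0$. Taking adjoints gives $\fm_r\fh_{r+1}=0$, so $\fm_r\fm_s=0$ for $r\ne s$. Since $B\bar B\neq0$ when $B\ne0$, the dimension of $\fh_r$ decreases and the process stops. Let $\cR$ be the commutative algebra generated by $\zeta^{\pm1}$ and all the $\fm_r$. We take $\fa=\fg\cap\cR$.

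\emph{Ellipticity.} Extend $\kappa\ne0$ complex linearly. If $\kappa$ does not vanish on both of $\zeta^{\pm1}$, use the relation $\zeta\cdot\zeta^{-1}=1$. Otherwise, suppose that it does not vanish on some $\fm_r$. Choose $B$ with $B,wB\in\fm_r$ and $(\kappa(B),\kappa(wB))\ne0$, and use the relation $\zeta\cdot B=\zeta^{-1}\cdot(wB)$. In both cases $\kappa\cdot\nabla q$ is a nontrivial combination of $\zeta$ and $\zeta^{-1}$, and so is nonzero almost everywhere. In the remaining case, $\kappa(A)\ne0$ for some $A\in\fa$, and we use the relation expressing $A$ as a polynomial in the generators.

\emph{Biderivations.} Every derivation $D$ maps $\fm_r$ into $\fh_r$. Indeed, for $B\in\fm_r$ and $B'\in\fm_s$ with $s<r$, we have $(DB)B'+B(DB')=0$. Multiplying by $\bar B'$ gives $\bar B'B'(DB)=0$, and hence $B'(DB)=0$.

Let $\beta$ be a biderivation. Put $V=\zeta^{-1}\beta(\zeta,\cdot)$ and $Z=\zeta^{-1}V\zeta$. By the Leibniz rule, for $a,b=\pm1$,
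\[
\beta(\zeta^a,\cdot)=a\zeta^aV,\qquad\beta(\zeta^a,\zeta^b)=ab\,\zeta^{a+b}Z .
\]
Take $B\in\fb_r$ and write $k=k_r$, $P=\zeta^{-1}VB$ and $Q=2\zeta^{-1}ZB$. Then $V(w^jB)=\zeta w^j(P+jQ)$. So both $w^j(P+jQ)$ and $w^{j+1}(P+jQ)$ lie in $\fh_r$ for $0\le j\le k$. Comparing consecutive values of $j$ shows that $w^jP,w^jQ\in\fh_r$ for $1\le j\le k$. It follows that $P$ and $P'=w(P+kQ)$ lie in $\fb_r$, and
\begin{equation}\label{eq:VB}
VB=\zeta P,\qquad 2kZB=\zeta^{-1}P'-\zeta P .
\end{equation}

Suppose first that $Z=0$. Then $wP=P'$, so $P\in\fh_r[k+1]=0$. Thus $\beta(\zeta,\cdot)=0$, and likewise $\beta(\cdot,\zeta)=0$. For $B'\in\fb_s$ we now have $\beta(w^iB,w^jB')=w^{i+j}\beta(B,B')$, so $\beta(B,B')\in\fh_r[k_r+k_s]=0$. Hence $\beta=0$.

Suppose instead that $Z\ne0$. We have $w^{-1}Z\in\fg_\C[2]$, while $\fh_r[2]=0$ at the last stage of the construction. So $ZB\ne0$ for some $r$ and some $B\in\fb_r$. By the Leibniz rule,
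\[
2\beta(wB,wB)-\beta(w^2B,B)-\beta(B,w^2B)=8Y,\qquad Y=w^2ZB^2 .
\]
Here $Y\ne0$ because $B$ is normal and commutes with $Z$. By \eqref{eq:VB}, $Y$ lies in the finite-dimensional space $\mathfrak s=\fg_\C\cap\cR\fm_r$, and $V$ preserves $\cR\fm_r$. So both $\zeta V$ and $\zeta^{-1}V$ preserve $\mathfrak s$.

We restrict to a formal integral curve of $V$. For $f\in\cR$ we have $BVf=V(Bf)-fVB\in\cR$, and $B$ divides $Y$ in $\cR$. So $V$ induces a derivation of the ring $\cR[Y^{-1}]$. Choose a point $\eta$ of the spectrum with $Y(\eta)\ne0$. The map $f\mapsto\sum_n(V^nf)(\eta)s^n/n!$ is a homomorphism to $\C[[s]]$ that turns $V$ into $d/ds$. We keep the same names for the images. Then $B$ and $Z=Y/(wB)^2$ are units, and so is $dw/ds=2wZ$.

The image $\mathcal P$ of $\mathfrak s$ contains $B$ and $wB$, and it is invariant under $\zeta^{\pm1}d/ds$. Since $\zeta^{-1}d/ds$ lowers every positive order of vanishing by one, the orders occurring in $\mathcal P$ are $0,1,\dots,l$ for some $l\ge1$. The vector field $(w-w(0))\zeta^{-1}d/ds$ also preserves $\mathcal P$. It has a simple zero, so it is a multiple of $\tau\,d/d\tau$ in a suitable formal coordinate $\tau$. Hence $\mathcal P$ is spanned by monomials, and is the space of polynomials in $\tau$ of degree at most $l$.

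Write $\zeta^{\pm1}d/ds=p_\pm(\tau)\,d/d\tau$. Applying these fields to $\tau$ and $\tau^l$ shows that $p_\pm$ are polynomials of degree at most $1$. So $w=p_+/p_-$ is a rational function of $\tau$ of degree one. On the other hand, $Z=Y/(wB)^2$ and $2\zeta Z=p_-\,dw/d\tau$ are rational in $\tau$. Thus $\zeta$ is rational in $\tau$, and $w=\zeta^2$ has even degree. This contradiction proves the lemma.
\end{proof}

\begin{proposition}\label{prop:closed}
There is an elliptic $\fa$ with no nonzero biderivation, all of whose derivations take values in $\fa_\C$.
\end{proposition}

\begin{proof}
Take $\fa$ of maximal dimension in Lemma~\ref{lem:seed}. Let $\fa'$ be spanned by $\fa$ and the images of all real derivations. If $D,D'$ are derivations, then $(A,A')\mapsto[DA,D'A']$ is a biderivation, and so vanishes. Thus $\fa'$ is abelian. It is an ideal because conjugation by $G$ preserves the space of derivations.

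If $q$ is a relation for $\fa$ and $D$ is a real derivation, then
\[
q_D(\eta)=\sum_b\partial_bq(\eta)\,\eta(De_b)
\]
is a relation for $\fa'$. Let $\kappa\in(\fa')^*$ be nonzero. If $\kappa|_\fa\ne0$, a relation for $\fa$ meets the ellipticity condition. Otherwise $\kappa\circ D\ne0$ for some $D$, and $\kappa\cdot\nabla q_D=(\kappa\circ D)\cdot\nabla q$. So $\fa'$ is elliptic.

The same computation shows that if a derivation $D'$ of $\fa'$ vanishes on $\fa$, then $D'\circ D$ is a derivation of $\fa$. Now let $\beta$ be a biderivation of $\fa'$. It vanishes on $\fa\times\fa$. Therefore $\beta(D\cdot,\cdot)$ and $\beta(\cdot,D\cdot)$ are biderivations of $\fa$, and vanish. Then so does $\beta(D_1\cdot,D_2\cdot)$ for all $D_1,D_2$, and $\beta=0$. By maximality, $\fa'=\fa$. The real and imaginary parts of a derivation are derivations, so this proves the proposition.
\end{proof}

We fix this $\fa$, identify it with $\R^d\supset\R^2$, and write $T^y=\exp y$ for all $y\in\R^d$. Let $\fd$ be the space of real derivations, and let $\cM\subset\mathrm{GL}_d(\R)$ be the group generated by their exponentials. Since $q_D$ is a relation whenever $q$ is, the group $\cM$ preserves the ideal of relations.

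\begin{lemma}\label{lem:rot}
Some nonzero real $\fa$-spectral projection $H_0$ of a component of $F$ has the following property. For each $M\in\cM$ there is a rotation $O_M$ with $H_0\circ T^{Mz}=H_0\circ T^{O_Mz}$ for all $z\in\R^2$.
\end{lemma}

\begin{proof}
Let $\mathcal V\subset\fa^*$ be the real zero set of the relations. For $\eta\in\mathcal V$ and $D\in\fd$, we have $(e^{sD}\zeta)(\eta)\,(e^{sD}\zeta^{-1})(\eta)=1$ for all $s\in\C$. An exponential polynomial without zeros is a single exponential. So $(D\zeta/\zeta)(\eta)$ is an eigenvalue of $D$, and is constant on each of the finitely many connected components of $\mathcal V$. These components are preserved by $\cM$. On a component $\mathcal V_0$, and on $-\mathcal V_0$, the function $M\zeta$ is therefore a fixed unimodular multiple of $\zeta$. Project to a set $\mathcal V_0\cup(-\mathcal V_0)$ on which $F$ has mass.
\end{proof}

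We append $H_0$ to the tuple $F$. The statement about joinings in Proposition~\ref{prop:rigid} remains true, and $F$ remains smooth for the action of $\fc$.

\section{Transport of joinings}\label{sec:transport}

We first choose a set of uniformly generic points. Use a compact model for $X$. Fix a countable set $\mathcal H$ of $\fa$-smooth waves, closed under $e_1,\dots,e_d$. We include in it the components of $F\circ\exp A$, for $A=0$ and for $A$ in a countable dense subset of $\fc$. We also include the spectral projections of a countable dense subset of $W_\C$ to all finite unions of dyadic cubes in $\fa^*$.

By Fact~\ref{fact:avg} and Egorov's theorem, there is a set $K$ with $\prob(K)>0.99$ on which the averages over $\rho B$ converge uniformly, for each rational ball $B\subset\R^d$ and each function in a given countable list. We put in the list a dense set of continuous functions $f$, and the functions $|H-f|^4$ for $H\in\mathcal H$. We also require that the averages of $H_0^2$ over centered discs in $\R^2$ converge uniformly on $K$. Finally, for $x\in K$ and $H\in\mathcal H$ we may assume that $y\mapsto H(T^yx)$ is smooth and is annihilated by $q(-i\nabla)$ for every relation $q$. The same is then true of $y\mapsto H(T^{My}x)$ for every $M\in\cM$.

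Let $x_n,x_n'\in K$, let $\rho_n\to\infty$, and let $M_n,M_n'\in\cM$ tend to the identity matrix. Along a subsequence, the image of Lebesgue measure under
\[
y\mapsto\big(y,\;T^{\rho_nM_ny}x_n,\;T^{\rho_nM_n'y}x_n'\big)
\]
converges to a measure $dy\,d\lambda_y$. Almost every $\lambda_y$ is a self-joining for the whole $\R^d$-action. We call $(\lambda_y)$ a \emph{limit family}. By approximation in $L^4$, the convergence also holds against polynomials of degree at most four in bounded translates of members of $\mathcal H$.

A self-joining $\lambda$ for the $\R^d$-action defines a contraction $\Lambda$ of $W_\C$, commuting with $\fa$, by
\[
\langle\Lambda H,H'\rangle=\int H(x')\overline{H'(x)}\,d\lambda .
\]
Given $H$ and $H'$, let $\sigma$ be the sum of their $\fa$-spectral measures. For the operator $\Lambda_y$ of $\lambda_y$, define the cross-spectral density $c(y,\eta)$, of modulus at most $1$, by
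\[
\langle\Lambda_yf(\eta)H,H'\rangle=\int f(\eta)\,c(y,\eta)\,d\sigma(\eta).
\]
Let $q_1,\dots,q_s$ be real generators of the ideal of relations, and let $N_\eta\subset\R^d$ be the span of the vectors $\nabla q_i(\eta)$. Put $\gamma(\kappa,\eta)=\max_i|\kappa\cdot\nabla q_i(\eta)|/|\kappa|$. By ellipticity and compactness of the sphere,
\begin{equation}\label{eq:nondeg}
\sup_{\kappa\ne0}\sigma\{\eta:\gamma(\kappa,\eta)\le\theta\}\to0\qquad(\theta\to0).
\end{equation}

\begin{lemma}\label{lem:transport}
Every limit family has the following properties.
\begin{enumerate}
\item[(i)] For almost every $\eta$, the function $c(\cdot,\eta)$ is invariant under translation by $N_\eta$.
\item[(ii)] For almost every $y$, almost every $\R^d$-ergodic component of $\lambda_y$ defines the same operator $\Lambda_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By density we may take $H,H'\in\mathcal H$ with bounded spectrum. Put $v(y)=H(T^{M_n'y}x_n')$ and $u(y)=H'(T^{M_ny}x_n)$. For a real relation $q$, write
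\[
q(\eta)-q(\eta')=\sum_b(\eta_b-\eta_b')\,q^b(\eta,\eta'),
\]
with polynomials $q^b$ satisfying $q^b(\eta,\eta)=\partial_bq(\eta)$. Since $q(-i\nabla)$ annihilates $u$ and $v$, the current
\[
J_b(y)=q^b(-i\nabla_y,i\nabla_{y'})\,v(y)\overline{u(y')}\,\big|_{y'=y}
\]
is divergence free. Rescaling by $\rho_n$ and passing to the limit gives
\begin{equation}\label{eq:div}
\operatorname{div}_y\int\nabla q(\eta)\,c(y,\eta)\,d\sigma(\eta)=0 .
\end{equation}
The same holds with $H$ replaced by its projection $H_I$ to any dyadic cube $I$. This proves (i).

For (ii) we adapt the proof of the velocity averaging lemma \cite{GLPS}. Let $p_n(y)$ be the average of $v\bar u$ over the ball of radius $\ell_n$ about $\rho_ny$. It converges weakly to $p(y)=\langle\Lambda_yH,H'\rangle$. By the mean ergodic theorem and a diagonal argument, we can let $\ell_n\to\infty$ so slowly that $|p_n|^2$ converges weakly to the mean of $|\langle\Lambda H,H'\rangle|^2$ over the ergodic components of $\lambda_y$. We arrange the same for all linear combinations of products of two members of $\mathcal H$. It is then enough to show that $r_n=\chi(p_n-p)$ tends to $0$ in $L^2$ for each $\chi\in C_c^\infty(\R^d)$.

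Split $H=\sum H_I$ over dyadic cubes of side $\epsilon$ and centers $\eta_I$, and split $r_n=\sum r_{n,I}$ accordingly. In every joining $|\langle\Lambda H_I,H'\rangle|\le\sigma(I)$, so
\begin{equation}\label{eq:small}
\limsup_n\|r_{n,I}\|\le C\sigma(I).
\end{equation}
Similarly, let $J_n$ be the averaged and rescaled current built from $H_I$, $H'$ and $q_i$. It equals $\nabla q_i(\eta_I)p_{n,I}$ up to an error whose local $L^2$ norm is asymptotically at most $C\epsilon\sigma(I)$. If $J$ is its weak limit, then $\operatorname{div}(\chi(J_n-J))=\nabla\chi\cdot(J_n-J)$ tends to $0$ in $H^{-1}$. The Fourier transform $\hat r_{n,I}$ tends to $0$ in $L^2$ on bounded sets. Therefore
\begin{equation}\label{eq:good}
\limsup_n\|\gamma(\cdot,\eta_I)\,\hat r_{n,I}\|\le C\epsilon\sigma(I).
\end{equation}
At each frequency $\kappa$, separate the cubes according to whether $\gamma(\kappa,\eta_I)>\theta$. Use \eqref{eq:good} for those where it is. For the others, use \eqref{eq:small} and the Cauchy--Schwarz inequality with weights $\sigma(I)$. If $\epsilon$ is small compared with $\theta$, this gives
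\[
\limsup_n\|r_n\|\le\frac{C\epsilon}\theta+C\sup_{\kappa\ne0}\sigma\{\gamma(\kappa,\cdot)\le2\theta\}^{1/2}.
\]
Let $\epsilon\to0$ and then $\theta\to0$, using \eqref{eq:nondeg}.
\end{proof}

We write $B_\rho$ for the ball of radius $\rho$ about $0$ in $\R^d$, and $\cE(y)=\cE(\lambda_y)$.

\begin{proposition}\label{prop:affine}
There is $\epsilon_0>0$ with the following property. If the average of $\cE(y)$ over $B_1$ is at most $\epsilon_0^2$, then there are $A_0\in\fc$ and $D\in\fd$, both of norm at most $1$, such that $\lambda_y$ is the graph of $\exp(A_0+Dy)$ for almost every $y\in\R^d$.
\end{proposition}

\begin{proof}
\emph{Step 1: where $\cE(y)$ is small, $\lambda_y$ is a graph.} Let $\lambda$ be an $\R^d$-ergodic self-joining with $\cE(\lambda)$ small, and decompose it under $\R^2$. By Markov's inequality and Proposition~\ref{prop:rigid}, at least two thirds of the components are graphs of elements $g\in G$ near the identity. The transformation $T^y\times T^y$ takes the graph of $g$ to the graph of
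\[
T^ygT^{-y}=T^{y-\Ad(g)y}g .
\]
By ergodicity, almost all components are graphs, and $\Ad(g)|_\fa$ is almost surely constant. For each $y$, both $g$ and $T^ygT^{-y}$ are near the identity with positive probability. So the subgroup $\{T^{y-\Ad(g)y}\}$ lies in a small neighborhood of the identity, and is trivial. Hence $g$ commutes with $\fa$, and by ergodicity it is almost surely constant.

Now use Lemma~\ref{lem:transport}(ii) and the faithfulness of $G$ on $W$. There is $\delta>0$ such that, wherever $\cE(y)<\delta$, the joining $\lambda_y$ is the graph of $\exp A(y)$, with $A(y)\in\fc$ and $|A(y)|^2\le C\cE(y)$.

\emph{Step 2: $\cE$ is small throughout $B_{1/2}$.} Let $\sigma$ now be the sum of the $\fa$-spectral measures of $F$ and of its derivatives along a basis of $\fc$. Let $e(y,\eta)$ be the density, with respect to $\sigma$, of the spectral measure of $F(x')-F(x)$ under $\lambda_y$. Then
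\begin{equation}\label{eq:spread}
\cE(y)=\int e(y,\eta)\,d\sigma(\eta),\qquad 0\le e(y,\eta)\le C\cE(y).
\end{equation}
When $\cE(y)\ge\delta$, the upper bound holds because $e\le4$. Otherwise it follows from Step 1 and the formula $F\circ\exp A-F=\int_0^1(AF)\circ\exp(sA)\,ds$, since $\exp(sA)$ commutes with the spectral projections.

By Lemma~\ref{lem:transport}(i), $e(\cdot,\eta)$ is invariant under $N_\eta$. Let $\varpi$ be the mixture, over $\sigma$, of the uniform probability measures on $N_\eta\cap B_{1/(2d)}$. Then \eqref{eq:spread} gives $\cE\le C\,\cE*\varpi$, and so $\cE\le C^d\,\cE*\varpi^{*d}$. By ellipticity, $N_\eta$ almost never lies in a given hyperplane. So $d$ independent choices of $N_\eta$ span $\R^d$, and $\varpi^{*d}$ has an integrable density. Since $\cE$ is bounded, its essential supremum on $B_{1/2}$ tends to $0$ with $\epsilon_0$. Thus $A(y)$ is defined and as small as we like on $B_{1/2}$.

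\emph{Step 3: $A(y)$ is affine on $B_{1/2}$.} For a relation $q$ and smooth vectors $H,H'$, equation \eqref{eq:div} reads
\begin{equation}\label{eq:system}
\sum_b\partial_b\big[f_b(A(y))\big]=0,\qquad f_b(A)=\big\langle(\partial_bq(\eta)H)\circ\exp A,\,H'\big\rangle .
\end{equation}
If $\kappa\ne0$ and $A\ne0$, then $(\kappa\cdot\nabla q)A\ne0$ for some $q$. By compactness we can collect the real and imaginary parts of finitely many equations \eqref{eq:system} into a system for which $\sum\kappa_bf_b'(0)$ is injective for every $\kappa\ne0$. Plancherel's theorem then gives
\[
\|\psi\|_{L^2}\le C\Big\|\sum_bf_b'(0)\partial_b\psi\Big\|_{H^{-1}}+C\|\psi\|_{H^{-1}} .
\]
Apply this to $\psi=\chi\,\delta_hA$, where $\delta_h$ is a difference quotient and $\chi\in C_c^\infty(B_{1/2})$. We have $\delta_h[f_b(A)]=(f_b'(0)+O(\|A\|_\infty))\,\delta_hA$, and difference quotients of bounded functions are locally bounded in $H^{-1}$. So $\|\psi\|_{L^2}\le C\|A\|_\infty\|\psi\|_{L^2}+C_\chi$, and $A\in H^1_{\rm loc}(B_{1/2})$.

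We may now use the chain rule in \eqref{eq:system}. For almost every $y$ it shows that
\[
e_b\mapsto\int_0^1e^{-sA}(\partial_bA)e^{sA}\,ds
\]
is a derivation. Its values lie in $\fa$ by Proposition~\ref{prop:closed}. For small $A\in\fc$, the map $A'\mapsto\int_0^1e^{-sA}A'e^{sA}\,ds$ is invertible on $\fc$ and is the identity on $\fa$. Hence the derivative $dA(y)$ lies in $\fd$. The second derivative of $A$, paired with any test function, is then a symmetric biderivation, and so vanishes. Thus $A(y)=A_0+Dy$ on $B_{1/2}$, with $A_0$ and $D$ small.

\emph{Step 4: continuation to $\R^d$.} Apply $\exp(A_0+Dy)$ to the first coordinate of $\lambda_y$. Since $D$ is a derivation, $\eta(Dv)=0$ for $v\in N_\eta$. So the new family still has properties (i) and (ii) of Lemma~\ref{lem:transport}, and hence satisfies \eqref{eq:spread}. Its function $\cE$ vanishes on $B_{1/2}$.

Suppose that $\cE$ vanishes on $B_r$. Then $e(\cdot,\eta)$ vanishes on $B_r+N_\eta$. If $y$ is just outside $B_r$, then $y\in B_r+N_\eta$ unless $N_\eta$ is nearly orthogonal to $y$. By \eqref{eq:nondeg}, this excludes a set of $\eta$ whose measure is uniformly small. Now \eqref{eq:spread} gives $\cE(y)\le\frac12\cE(y)$, so $\cE$ vanishes on a larger ball. It therefore vanishes almost everywhere, and by Step 1 the new joinings are diagonal.
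\end{proof}

\section{Counting patterns and proof of Theorem~\ref{thm:erg}}\label{sec:count}

Write $u_{x,M}(y)=F(T^{My}x)$, and let $\|\cdot\|_\rho$ be the root mean square over $B_\rho$. Fix $\epsilon\le\epsilon_0$, small in terms of $d$ and $F$. Choose a finite set $\Gamma$, inside our countable subset of $\fc$, such that every $F\circ\exp A_0$ with $A_0\in\fc$ and $|A_0|\le1$ is within $\epsilon/10$ of $F\circ\exp A$ for some $A\in\Gamma$. Choose $0<\tau\le1$ with $\|F\circ T^y-F\|\le\epsilon/10$ for $|y|\le\tau$. Let $\cM_\rho$ be a maximal $\tau/\rho$-separated subset of $\cM$ in the operator norm. Finally, put
\[
L=2|\Gamma|.
\]
The point of the next lemma is that $|\Gamma|$ alternatives suffice to cross a ratio of scales as large as $L$.

\begin{lemma}\label{lem:step}
Let $R$ be large enough and $\rho\ge R$. Suppose that $x,x'\in K$, that $M,M'\in\cM$ are within $6/R$ of the identity, and that $\|u_{x,M}-u_{x',M'}\|_\rho\le\epsilon$. Then there are $A\in\Gamma$ and $M''\in\cM_{L\rho}$ with $|M''-M'|\le3/\rho$ and
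\[
\|u_{\exp(A)x,M}-u_{x',M''}\|_{L\rho}\le\epsilon/2 .
\]
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $R\to\infty$ and form a limit family. Proposition~\ref{prop:affine} provides $A_0$ and $D$. Choose $A\in\Gamma$ to approximate $A_0$, and choose $M_n''\in\cM_{L\rho_n}$ within $\tau/(L\rho_n)$ of $M_n'e^{-D/\rho_n}$. Along a subsequence, $\rho_n(M_n''-M_n')\to D'-D$ for a matrix $D'$ with $|D'|\le\tau/L$. The norm in the lemma then converges to the root mean square over $y\in B_L$ of
\[
\|F\circ\exp A-F\circ\exp(A_0+D'y)\|\le\epsilon/5 .
\]
This is a contradiction.
\end{proof}

We also need to recover $M$ from $u_{x,M}$. There is $c_0>0$, depending only on $F$ and the action, such that for large $R$
\begin{equation}\label{eq:sep}
\|u_{x,M}-u_{x,M'}\|_{1/|M-M'|}\ge c_0
\end{equation}
whenever $x\in K$ and $M\ne M'$ are within $6/R$ of the identity. Indeed, any limit of the left side as $R\to\infty$ is the root mean square over $B_1$ of $\|F\circ T^{D'y}-F\|$, for a matrix $D'$ of norm $1$. This is bounded below, because no nonzero element of $\fa$ annihilates $F$.

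\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Fix a large $R$ and put $\rho_j=RL^j$.

\emph{Step 1: a popular pattern on $\R^d$.} By Fact~\ref{fact:avg} and the separability of $L^2(B_R)$, there is a set $E_0\subset K$ of positive measure with two properties. For $x\in E_0$ and $\rho\ge R/2$, we have $T^yx\in K$ for $98\%$ of $y\in B_\rho$. For $x,x'\in E_0$, we have $\|u_{x,1}-u_{x',1}\|_R\le\epsilon$.

We construct sets $E_0\supset E_1\supset\cdots$ and measurable maps $M_j:E_j\to\cM$, starting from $M_0=1$, such that
\[
\|u_{x,M_j(x)}-u_{x',M_j(x')}\|_{\rho_j}\le\epsilon\qquad(x,x'\in E_j).
\]
Given $E_j$, fix one of its points as $x$ and apply Lemma~\ref{lem:step} to every $x'\in E_j$. Let $E_{j+1}$ be the set of $x'$ that receive the most likely $A\in\Gamma$, and put $M_{j+1}(x')=M''\in\cM_{\rho_{j+1}}$. The triangle inequality gives the required bound. The matrices stay within $\sum_j3/\rho_j\le6/R$ of the identity, and
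\[
\prob(E_n)\ge|\Gamma|^{-n}\prob(E_0).
\]

\emph{Step 2: a popular pattern on $\R^2$.} Fix $n\ge1$ and write $\rho=\rho_n$ and $M=M_n$. Let $u_*$ be one of the functions $u_{x,M(x)}$ with $x\in E_n$. For each $x\in E_n$, at least half of the points $y\in B_{\rho/2}$ satisfy the following conditions, with $C_1$ depending only on $d$:
\begin{enumerate}
\item[(a)] the point $p(x)=T^{M(x)y}x$ lies in $K$;
\item[(b)] the root mean square of $u_{x,M(x)}-u_*$ is at most $C_1\epsilon$ on every ball about $y$ of radius at most $\rho/2$;
\item[(c)] the same bound holds on the disc $y+\{z\in\R^2:|z|\le\rho/2\}$.
\end{enumerate}
Here we use the choice of $E_0$, the Hardy--Littlewood maximal inequality and Fubini's theorem, respectively. Fix a point $y$ that works for a subset $E\subset E_n$ with at least half of its measure.

Suppose that $x,x'\in E$ and $p(x)=p(x')$. Since we may assume $2C_1\epsilon<c_0$, conditions (a) and (b) and the bound \eqref{eq:sep} force $|M(x)-M(x')|\le2/\rho$. The set $\cM_\rho$ is $\tau/\rho$-separated, so the map $p$ has multiplicity bounded independently of $n$. It preserves measure on each set where $M$ is constant. Therefore
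\begin{equation}\label{eq:lower}
\prob(p(E))\ge c\,|\Gamma|^{-n}
\end{equation}
with $c>0$ independent of $n$.

By (c) and Lemma~\ref{lem:rot}, for almost every $p\in p(E)$ there is a rotation $O$ such that $z\mapsto H_0(T^{Oz}p)$ is within $C_1\epsilon$ of one fixed function, in root mean square on the disc $|z|\le\rho/2$. By (a), its own root mean square is at least $\|H_0\|/2$. Rescale the fixed function to have root mean square $1$, and call it $h$. With $O_\varphi$ the rotation by $\varphi$, define the waves
\[
Y_\varphi=\frac4{\pi\rho^2}\int_{|z|\le\rho/2}h(z)\,H_0\circ T^{O_\varphi z}\,dz .
\]
If $\epsilon$ is small, then $\sup_\varphi|Y_\varphi|\ge\|H_0\|/4$ almost everywhere on $p(E)$.

\emph{Step 3: no pattern is that popular.} For $f$ supported in a disc of radius $\rho$, the standard trace inequality gives $\int_{S^1}|\hat f|^2\le C\rho\int|f|^2$. Since $H_0$ has bounded spectral density, it follows that
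\[
\|Y_\varphi\|^2\le C/\rho,\qquad\|\partial_\varphi Y_\varphi\|^2\le C\rho .
\]
By Lemma~\ref{lem:four} the same bounds hold for the $L^4$ norms. Hence
\[
\E\sup_\varphi Y_\varphi^4\le\int_0^{2\pi}\E\big[Y_\varphi^4+4|Y_\varphi|^3|\partial_\varphi Y_\varphi|\big]\,d\varphi\le\frac C\rho .
\]
By Markov's inequality, $\prob(p(E))\le C/\rho\le C(2|\Gamma|)^{-n}$. For large $n$ this contradicts \eqref{eq:lower}.
\end{proof}

\section{Conclusion}

We have shown that, in two dimensions, the random wave law is equivalent to equidistribution in phase space at the scale of the wavelength. For a general negatively curved surface that equidistribution is still open, but there is no further obstacle to Gaussianity. On a compact congruence surface, where quantum unique ergodicity is known for Hecke eigenfunctions \cite{Li}, Theorem~\ref{thm:fourth} reduces the law to the single inequality $\limsup\int\phi_n^4\,dm\le3$.

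The proof uses compactness at several points and gives no rate of convergence. It yields convergence in distribution, which does not see the rare large values that govern high moments and sup norms. For the same reason it concerns most small balls, whereas \cite{dCI} treats all of them at once for random harmonics. It would be interesting to make Theorem~\ref{thm:erg} quantitative, and to decide whether it holds on $\R^d$ for $d\ge3$. There a nonzero vector can be a sum of two unit vectors in infinitely many ways, so the proof of Lemma~\ref{lem:four} does not apply.

\end{document}
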